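\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\G}{\mathcal G}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\tY}{\widetilde Y}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1.}\ }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{The Perimeter Law for Fluctuations about the Circular Law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Take an $N\times N$ matrix with independent, identically distributed complex entries of mean zero and variance $1/N$. We prove that the number of eigenvalues in a region is asymptotically Gaussian, with variance $\sqrt N/(2\pi^{3/2})$ times the length of the part of its boundary inside the unit disk. The region may cross the edge of the spectrum, or shrink at any mesoscopic rate. The entries must have all moments and satisfy a nondegeneracy condition, which holds whenever they have a density. The best earlier bound on this variance for non-Gaussian entries was $N^{39/40+o(1)}$.
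\end{abstract}

\section{Introduction}

Let $\chi$ be a complex random variable such that
\begin{equation}\label{chi}
\E\chi=\E\chi^2=0,\qquad \E|\chi|^2=1,\qquad \E|\chi|^p<\infty\ \text{ for all }p,
\end{equation}
and let $Y$ be the $N\times N$ matrix whose entries are independent copies of $\chi/\sqrt N$. Gaussian $\chi$ gives Ginibre's ensemble \cite{G}. For every such $\chi$ the eigenvalues $\lambda_1,\dots,\lambda_N$ obey the {\em circular law} \cite{B,TV1}: a region $\Omega$ holds about $N|\Omega\cap\D|/\pi$ of them, where $\D$ is the unit disk. Our subject is the size and the distribution of the error. We write
\[
X(f)=\sum_{k=1}^N f(\lambda_k),\qquad X^\circ(f)=X(f)-\frac N\pi\int_\D f,\qquad \#\Omega=X(\mathbf 1_\Omega).
\]

For Ginibre's ensemble, Rider \cite{R} showed that the number variance is asymptotic to $\sqrt N/\pi^{3/2}$ in a sector and to $(a+b)\sqrt{N/\pi}$ in the annulus $a<|z|<b$. He deduced central limit theorems from the Costin--Lebowitz theorem \cite{CL}, and suggested that more general ensembles should behave alike. Both formulas are proportional to the perimeter. This is now known for general sets in the Ginibre and normal matrix models \cite{CE,L,LMO,MMO}, always through their determinantal structure.

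Without that structure, smooth statistics are well understood: they have Gaussian fluctuations of order one \cite{CES2,CES3}, as in the Gaussian case \cite{RV}. Much less is known about counts. Tao and Vu \cite{TV2} treat disks of nearly microscopic size when four moments of $\chi$ are Gaussian. Cipolloni, Erd\H os and Kolupaiev \cite{CEK} prove $\Var\#\Omega\le N^{39/40+o(1)}$ for smooth domains strictly inside $\D$ when $\chi$ has a density, with mesoscopic and real analogues. They expect the true order to be $\sqrt N$ and leave this open. Lachi\`eze-Rey \cite{LR} reaches nearly perimeter order for disks on small mesoscopic scales, after averaging over the center.

We prove the perimeter law with its exact constant, and the central limit theorem, for complex entries. Besides (\ref{chi}) we assume throughout that
\begin{equation}\label{nd}
\text{the law of $\chi$ is not carried by a real algebraic curve of degree at most }100 .
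\end{equation}
This holds if $\chi$ has a density. It also holds for many discrete laws, such as any whose support contains a $101\times101$ grid. The law does not depend on $N$.

By a {\em curve} we mean a finite union $\Gamma$ of compact simple $C^1$ arcs, any two of which share finitely many points. It is {\em transversal} if none of its arcs is tangent to the unit circle. A {\em region} is a bounded open set whose boundary is a curve and which, except at finitely many points, lies on one side of that curve.

\begin{thm}\label{t1}
Let $\Omega$ be a region with transversal boundary, and let $\sigma^2=\operatorname{length}(\partial\Omega\cap\D)/(2\pi^{3/2})$. As $N\to\infty$,
\[
\Var\#\Omega=\sigma^2\sqrt N+o(\sqrt N),\qquad \frac{\#\Omega-N|\Omega\cap\D|/\pi}{N^{1/4}}\ \Longrightarrow\ \mathcal N(0,\sigma^2).
\]
\end{thm}

The constant does not depend on $\chi$, whereas the variance of a smooth statistic involves its fourth cumulant \cite{CES2}. Since $\|Y\|\le3$ with overwhelming probability, sectors may be cut off at $|z|=4$. Rider's two formulas and his central limit theorems for fixed sectors and annuli therefore hold for all $\chi$ as above. The same law holds on every scale above the eigenvalue spacing.

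\begin{thm}\label{t2}
Let $\Omega$ be any region, $|z_0|<1$, $0<\alpha<1/2$ and $\Omega_N=z_0+N^{-\alpha}\Omega$. With $\sigma^2=\operatorname{length}(\partial\Omega)/(2\pi^{3/2})$,
\[
\Var\#\Omega_N=(\sigma^2+o(1))N^{1/2-\alpha},\qquad \frac{\#\Omega_N-N|\Omega_N|/\pi}{N^{1/4-\alpha/2}}\ \Longrightarrow\ \mathcal N(0,\sigma^2).
\]
\end{thm}

Both theorems come from one statement. In the {\em macroscopic setting} let $\Gamma_N=\Gamma$ be a transversal curve, $z_0=0$ and $R=1$. In the {\em mesoscopic setting} let $\Gamma_N=z_0+R\Gamma$ for a curve $\Gamma$, with $|z_0|<1$ and $R=N^{-\alpha}$, $0<\alpha<1/2$. Put $\nu=R\sqrt N$ and
\[
K_N(z,w)=\frac N\pi e^{N(z\bar w-|z|^2/2-|w|^2/2)},\qquad V_N(f)=\frac12\int_\D\int_\D|f(z)-f(w)|^2|K_N(z,w)|^2 .
\]

\begin{thm}\label{t3}
Let $f=f_N$ be uniformly bounded real Borel functions supported within $O(R)$ of $z_0$. Suppose that $f$ is locally constant off a set $\Sigma_N$, made of boundedly many arcs of total length $O(R)$ that lie within $O(N^{-1/2})$ of $\Gamma_N$. Then
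\[
\E X^\circ(f)^2=V_N(f)+o(\nu),\qquad \E X^\circ(f)=o(\sqrt\nu),
\]
and if $V_N(f)/\nu\to\sigma^2$ then $X^\circ(f)/\sqrt\nu\Rightarrow\mathcal N(0,\sigma^2)$.
\end{thm}

Linear combinations of indicators give joint Gaussian limits. In particular, two sectors with exactly one edge in common have covariance $\pm\sqrt N/(2\pi^{3/2})+o(\sqrt N)$. The theorem also covers the sectors and annuli of width $c/\sqrt N$ considered in \cite{R}: to leading order their variances are those of Ginibre's ensemble.

\medskip\noindent{\bf Remark.} We expect (\ref{nd}) to be unnecessary, but our proof uses it. Entries uniform on $\{\pm1,\pm i\}$, for example, are not covered. Neither are real matrices, nor boundaries tangent to the unit circle.

\medskip
The difficulty is that the boundary consists of $\sqrt N$ microscopic pieces, so their covariances must be controlled to $o(N^{-1/2})$. We use (\ref{nd}) to match $100$ moments of $\chi$ with a law that has a Gaussian component of order one. For that law we start from the formula for the correlation functions due to Maltsev and Osman \cite{MO}, who used it to prove bulk universality at bounded microscopic distances; the scheme goes back to Johansson \cite{J}. The main new point is that no expansion of the covariances is needed. It is enough that a correlation function is {\em smooth} in any variable lying far from the others, because the pieces can be given many vanishing moments.

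Section 2 derives the formulas and Section 3 their asymptotics. Section 4 treats the number statistics when there is a Gaussian component, and Section 5 removes it. The published results that we use are stated in Section 6 as (A1)--(A4).

A quantity is {\em negligible} if it is smaller than every power of $N$. An event holds {\em with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $a\prec b$ if $|a|\le N^\ep b$ w.o.p.\ for every $\ep>0$. For matrices, $|B|^2=B^*B$ and $\langle B\rangle=N^{-1}\Tr B$.

\section{Correlation Formulas}

\begin{lemma}\label{match}
There are $t\in(0,1/2)$ and a finitely supported $\chi'$ satisfying (\ref{chi}) such that $\sqrt{1-t}\,\chi'+\sqrt t\,\gamma$, with $\gamma$ an independent standard complex Gaussian, has the same mixed moments as $\chi$ up to order $100$.
\end{lemma}

\pf{Proof} Let $\mathcal C$ be the convex hull of the vectors $((\Re z)^i(\Im z)^j)_{1\le i+j\le100}$, $z\in\C$. The moment vector of $\chi$ is interior to $\mathcal C$. Otherwise a supporting hyperplane would give a nonzero polynomial $p\ge0$ of degree at most $100$ with $\E p(\chi)=0$, contradicting (\ref{nd}). The moments required of $\chi'$ solve a triangular system, depend continuously on $t$, and equal those of $\chi$ at $t=0$. For small $t$ they thus form a point of $\mathcal C$, which is the moment vector of a finitely supported law. \qed

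Until Section 5 we study only the matrix
\[
\tY=A+\sqrt s\,G,\qquad s=t/N,
\]
where $A$ has independent entries distributed as $\sqrt{(1-t)/N}\,\chi'$ and $G$ has independent standard complex Gaussian entries. Let $\D_N=\{|z|\le1-N^{-1/3}/10\}$.

\begin{lemma}\label{good}
W.o.p., $\|A\|\le3$ and for all $z\in\D_N$ there is a unique $x(z)>0$ such that
\[
h(z)=x(z)+|A-z|^2\qquad\text{satisfies}\qquad \Tr h(z)^{-1}=1/s .
\]
Moreover, with $\psi(z)=\langle h(z)^{-1}(A-z)^*\rangle$,
\begin{equation}\label{xh}
|x(z)-t^2(1-|z|^2)|\le N^{-1/2},\qquad h(z)\ge c,\qquad |\psi(z)+\bar z|\le N^{-2/5}.
\end{equation}
If $z$ and $\bar z$ are replaced by independent variables, then $x$, $h^{-1}$ and $\psi$ extend to bounded holomorphic functions on a polydisk of fixed radius about each $(z,\bar z)$, and $\Tr h^{-1}=1/s$ there.
\end{lemma}

\pf{Proof} Let $x_0=t^2(1-|z|^2)\ge cN^{-1/3}$. For $|x-x_0|\le N^{-1/2}$, rescaling (A1) gives $\langle(x+|A-z|^2)^{-1}\rangle-w(x)\prec N^{-2/3}$, where $w>0$ solves
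\[
w=\frac{1+(1-t)w}{x(1+(1-t)w)^2+|z|^2}.
\]
Here $w(x_0)=1/t$. Also $w'\le-w^2$, since $w$ is an average of functions $(x+\lambda)^{-1}$. This proves that $x(z)$ exists, and gives the first bound. If $|z|^2\le1-t/2$ then $x(z)\ge c$; otherwise $|A-z|^2\ge c$ by (A3). The entrywise part of (A1) gives $\langle(x_0+|A-z|^2)^{-1}(A-z)^*\rangle+\bar z\prec N^{-5/12}$, and replacing $x_0$ by $x(z)$ costs $O(N^{-1/2})$. The last claim is the holomorphic implicit function theorem, since $h\ge c$ and $\langle h^{-2}\rangle\ge t^{-2}$. \qed

From now on we condition $A$ on this event. That changes moments of our statistics by negligible amounts. Let $\rho_k^A$ be the $k$-point correlation function of $\tY$ given $A$, and $\rho_k$ its average over $A$.

Fix $z_1,\dots,z_k\in\D_N$. Put $x_j=x(z_j)$, $h_j=h(z_j)$, $\Pi(z)=\prod_{i<j}|z_i-z_j|^2$, and let $Z$, $x$, $h$ be the (block) diagonal matrices with entries $z_j$, $x_j$, $h_j$. For a $k\times k$ matrix $Q$ and a square matrix $B$ set
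\[
M(Q,B)=\begin{pmatrix}Q\otimes1&-\mathcal B\\ \mathcal B^*&Q^*\otimes1\end{pmatrix},\qquad \mathcal B=1\otimes B-Z\otimes 1 .
\]
We write $\A$ for $\mathcal B$ when $B=A$, and usually omit $\otimes1$.

Next we build a random orthonormal frame from independent standard Gaussian vectors $\xi_1,\dots,\xi_k\in\C^N$. Given $v_1,\dots,v_{j-1}$, let $P_j$ project onto their orthogonal complement, which has dimension $n_j=N-j+1$. Define
\[
h_j'=x_j+|P_j(A-z_j)P_j|^2,\qquad v_j=\frac{h_j'^{-1/2}P_j\xi_j}{|h_j'^{-1/2}P_j\xi_j|},\qquad y_j=n_js\,\frac{\xi_j^*P_jh_j'^{-1}P_j\xi_j}{|P_j\xi_j|^2}-1 .
\]
Let $A_j$ be the compression of $A$ to $\{v_1,\dots,v_j\}^\perp$, and put
\[
\omega=\prod_{j=1}^k e^{-n_jI(y_j)}\,x_j^{j-1}\frac{\det h_j}{\det h_j'},\qquad I(y)=\log(1+y)+\frac1{1+y}-1\ge0 .
\]
Since $h_j-h_j'$ has bounded rank and $h_j'\ge x_j$, we have $0\le\omega\le N^C$.

\begin{prop}\label{formula}
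There is a constant $c_N\asymp N^{k^2+k/2}$, depending only on $N,k,t$, such that
\begin{equation}\label{rho}
\rho^A_k(z_1,\dots,z_k)=c_N\Pi(z)\,\E\Bigl[\omega\int_{\C^{k\times k}}F(Q)\,dQ\Bigr],\qquad F(Q)=e^{-\Tr(Q^*Q-x)/s}\,\frac{\det M(Q,A_k)}{\det h}.
\end{equation}
\end{prop}

\pf{Proof} We use two known identities. The first comes from $k$ steps of the Schur decomposition (\cite[Sections 4--5]{MO}, following \cite{EKS}):
\[
\rho_k^A=\Pi(z)\int\prod_{j=1}^k\frac{e^{-|(A_{j-1}-z_j)v_j|^2/s}\,dv_j}{\pi s^{n_j}(n_j-1)!}\ \E\prod_{j=1}^k|\det(A_k+\sqrt sG'-z_j)|^2 .
\]
Here $A_0=A$, $dv_j$ is the uniform probability on the unit sphere of $\{v_1,\dots,v_{j-1}\}^\perp$, and $G'$ is standard Gaussian of size $N-k$. The second is the duality \cite{Gr,MO}
\[
\E\prod_{j=1}^k|\det(B+\sqrt sG'-z_j)|^2=(\pi s)^{-k^2}\int e^{-\Tr Q^*Q/s}\det M(Q,B)\,dQ .
\]
It is obtained by writing the determinants as Grassmann integrals, averaging over $G'$, and linearizing the quartic term with $Q$.

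Now let $H>0$ act on $\C^n$ and let $u$ be uniform on the sphere. The vector $v=H^{-1/2}u/|H^{-1/2}u|$ has density $\det H\,(v^*Hv)^{-n}$, and $v^*Hv=1/u^*H^{-1}u$. Take for $H$ the restriction of $h_j'$ to the range of $P_j$, so that $\det H=x_j^{1-j}\det h_j'$. Then $e^{-|(A_{j-1}-z_j)v_j|^2/s}dv_j$ is the law of our random $v_j$ multiplied by
\[
(n_js/e)^{n_j}\,e^{x_j/s}\,e^{-n_jI(y_j)}/\det H .
\]
Stirling's formula gives the order of $c_N$. \qed

The $Q$-integral is localized by a quantitative form of Fischer's inequality; the inequality itself is also used in \cite{MO}. Define $F_0$ as $F$, but with $A$ in place of $A_k$, and let
\[
\Psi(Q)=\|Q^*Q-x\|+\|QQ^*-x\|+\|[Q,Z]\| .
\]

\begin{lemma}\label{conf}
$|F_0(Q)|+N^{-k^2}|F(Q)|\le C\exp(-cN\min(\Psi,\Psi^2))$.
\end{lemma}

\pf{Proof} Let $M=M(Q,A)$ and
\[
H=M^*M+\frac1N=\begin{pmatrix}Q^*Q+\A\A^*&[Q^*,Z]\\ [Q^*,Z]^*&QQ^*+\A^*\A\end{pmatrix}+\frac1N .
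\]
Then $|\det M|\le(\det H)^{1/2}$. As $M(Q,A_k)$ is a compression of $M$ of codimension $2k^2$, also $|\det M(Q,A_k)|\le N^{k^2}(\det H)^{1/2}$.

View $H$ as a $2k\times2k$ array of $N\times N$ blocks, and let $H_0$ be its block diagonal part. The matrix $B=H_0^{-1/2}(H-H_0)H_0^{-1/2}$ is traceless with spectrum in $(-1,2k-1]$. Hence
\[
\log\det H-\log\det H_0=\Tr\log(1+B)\le-c\Tr B^2\le-c\,\|H_0\|^{-2}\Tr(H-H_0)^2 .
\]
The last trace is $N$ times the sum of the squared moduli of the off-diagonal entries of $Q^*Q$, $QQ^*$ and (twice) $[Q,Z]$.

For the diagonal blocks let $\phi_j(y)=\log\det(y+|A-z_j|^2)-y/s$. We have $\phi_j'(x_j)=0$ and $\phi_j''(y)\le-N(y+16)^{-2}$, so
\[
\phi_j(y)\le\phi_j(x_j)-cN\min(|y-x_j|,|y-x_j|^2).
\]
Apply this at $y=(Q^*Q)_{jj}+1/N$ and $y=(QQ^*)_{jj}+1/N$; the shifts by $1/N$ cost a constant factor. For bounded $Q$ the two estimates give the bound $Ce^{-cN\Psi^2}$. For large $Q$ the diagonal blocks alone give $Ce^{-cN\|Q\|^2}$, and $\Psi\le C\|Q\|^2$. \qed

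Finally we put $F$ in a form suited to small $\Psi$. Set
\[
Q=Ux^{1/2},\qquad D=U^*U-1,\qquad E=Z-U^{-1}ZU,\qquad T=h^{-1}(xD+\A^*E),
\]
so that $dQ=\prod_jx_j^k\,dU$. Taking a Schur complement and conjugating by $x^{1/2}$,
\[
\det M(Q,A)=\det(Q^*Q+\A^*Q^{-1}\A Q)=\det(h+xD+\A^*E).
\]
By the choice of $x(z)$ we have $\Tr T=\Tr(xD)/s+N\Tr\psi(Z)E$, and the first term cancels the Gaussian weight. When $\Psi$ is small, the formula for $M^*M$ and $h\ge c$ show that $M(Q,A)^{-1}$ is bounded. If also $\|T\|\le1/2$, Jacobi's identity for minors gives
\begin{equation}\label{SJ}
\begin{gathered}
F_0=e^S,\qquad F=e^SJ,\\
S=N\Tr\psi(Z)E+\Tr[\log(1+T)-T],\qquad J=\det(\mathcal V^*M(Q,A)^{-1}\mathcal V),
\end{gathered}
\end{equation}
where $\mathcal V=1_{2k}\otimes(v_1,\dots,v_k)$. The determinant $J$ has fixed size, and $S$ does not involve the frame.

\section{Isolated Points and Clusters}

In this section $k$ is fixed, $\ep>0$ is small and $\Lambda=N^\ep$. We write $\tO(a)$ for $O(\Lambda^Ca)$, where $C$ depends only on $k$.

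\begin{prop}\label{iso}
Fix $C'>0$. There is a constant $C_k$ such that, for all small $\ep$, the following holds. Suppose that $z_1,\dots,z_{k-1},w$ are in one of two positions:
\begin{enumerate}
\item[\rm(I)] all of them have modulus at most $1-\kappa$, where $\kappa=\Lambda^{-1}$;
\item[\rm(II)] $k=2$, both $1-|z_1|$ and $1-|w|$ lie in $[\kappa,8\kappa]$ for some $\kappa\in[N^{-1/3}/2,1/16]$, and $|z_1-w|\le C'\bigl||z_1|-|w|\bigr|$.
\end{enumerate}
Let $0<d\le\kappa$ with $d\le|z_j-w|$ for all $j<k$, and let $r=d\Lambda^{-C_k}$. Then on the disk $|z-w|\le r$ the function $z\mapsto\rho_k(z_1,\dots,z_{k-1},z)$ differs by a uniformly negligible amount from a smooth function $u$ with
\[
|\nabla^iu|\le C(i)\,N^{C_k}r^{-i}\qquad\text{for all }i\ge0 .
\]
\end{prop}

\pf{Proof} Fix $A$, and let $z_k=z$ range over $|z-w|\le cd$ with $c$ small. By (\ref{xh}), $x_j\ge c\kappa$ and $x_j=\tO(\kappa)$ for all $j$. We discard negligible parts of (\ref{rho}) and continue the rest analytically in $z$ and $\bar z$.

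{\em The domain of integration.} Let $\U$ be the set of $U$ such that
\[
\|D\|\le\Lambda^2\kappa^{-1}N^{-1/2},\qquad |U_{ij}|\,|z_i-z_j|\le\Lambda^2N^{-1/2}\quad\text{for all }i,j,
\]
where in this definition $z_k=w$. Thus $\U$ does not depend on $z$, and $\|D\|\le1/2$ on $\U$. We claim that $\Psi(Ux^{1/2})\le\Lambda N^{-1/2}$ implies $U\in\U$. The bound on $D$ follows from $Q^*Q-x=x^{1/2}Dx^{1/2}$. In position (I) the second bound follows from that on $[Q,Z]$. In position (II) use
\[
[Q,x]=Q(x-Q^*Q)+(QQ^*-x)Q,\qquad\|Q\|=O(\sqrt\kappa),
\]
which gives $|U_{ij}||x_i-x_j|=O(\Lambda N^{-1/2})$. There $|z_1-z|=O(|x_1-x_2|+N^{-1/2})$ by (\ref{xh}), and the claim follows. By Lemma \ref{conf} the complement of $\U$ contributes negligibly to (\ref{rho}).

Now replace $(z,\bar z)$ by $\zeta=(\zeta_1,\zeta_2)$ in the polydisk of radius $cd$ about $(w,\bar w)$. We keep $U$, $U^*$ and the $\xi_j$ fixed. The vectors $v_1,\dots,v_{k-1}$ and the first $k-1$ factors of $\omega$ do not depend on $\zeta$.

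{\em The frame and the weight.} On the polydisk $h_k'$ moves by at most $x(w)/2$. So $h_k'^{-1}$ and $h_k'^{-1/2}$ are holomorphic, and $\|h_k'^{-1}\|=O(1/\kappa)$. The difference $h_k'^{-1}-h_k^{-1}$ has bounded rank. Therefore
\begin{equation}\label{y}
y_k=\frac{\xi_k^*B_k\xi_k}{|P_k\xi_k|^2},\qquad B_k=n_ksP_kh_k'^{-1}P_k-P_k,
\end{equation}
where $\Tr B_k=O(1/\kappa)$ and the Hilbert--Schmidt norm of $B_k$ is $O(\sqrt N)$. The matrix $B_k$ is independent of $\xi_k$. By concentration of Gaussian quadratic forms and a net argument, the event $\mathcal E$ that $|y_k|\le\Lambda N^{-1/2}$ on the whole polydisk holds w.o.p. Its complement contributes negligibly to (\ref{rho}).

On $\mathcal E$ we have $n_kI(y_k)=\tO(1)$. The quantities $v_k$, $v_k^*$ and $\det h_k/\det h_k'$ have holomorphic continuations bounded by $N^C$. For $U\in\U$ the value of $\Psi$ at the center is $\tO(N^{-1/2})$, and $M(Q,A)$ moves by a small constant on the polydisk. So $J$ is also holomorphic and bounded by $N^C$.

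{\em The exponent.} For $U\in\U$ both $xD$ and $E=U^{-1}[U,Z]$ are $\tO(N^{-1/2})$ on the polydisk. Hence $\Tr[\log(1+T)-T]=\tO(1)$. For the other term of $S$ write
\[
\Tr\psi(Z)E=\sum_{i,j}\mu_{ij}\,\psi(z_j)(z_j-z_i),\qquad \mu_{ij}=U_{ij}(U^{-1})_{ji}.
\]
Since $[U^{-1},Z]=-U^{-1}[U,Z]U^{-1}$, both $\mu_{kj}$ and $\mu_{jk}$ are $\tO(N^{-1}|w-z_j|^{-2})$ for $j<k$. All rows and columns of $\mu$ sum to one, so $\sum_{j<k}\mu_{kj}=\sum_{j<k}\mu_{jk}$. The change in the trace between the center and $\zeta$ is therefore
\[
(\zeta_1-w)\sum_{j<k}\mu_{kj}\bigl(\psi(w)-\psi(z_j)\bigr)+\bigl(\psi(\zeta)-\psi(w)\bigr)\sum_{j<k}\mu_{jk}(\zeta_1-z_j).
\]
As $\psi$ is Lipschitz and $d\le|w-z_j|$, this is $\tO(1/N)$.

We have shown that $S-n_kI(y_k)$ varies by $\tO(1)$ on the polydisk. By the Schwarz lemma it varies by at most $1$ on the polydisk of radius $2r$, if $C_k$ is large. At the center its real part is bounded above, by Lemma \ref{conf} and $I\ge0$. Thus
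\[
c_N\Pi(z)\prod_jx_j^k\ \E\Bigl[\mathbf 1_{\mathcal E}\,\omega\int_\U e^SJ\,dU\Bigr]
\]
has a holomorphic continuation to the smaller polydisk, bounded by $N^C$. Apply Cauchy's estimates and average over $A$. \qed

The second estimate identifies the correlations of several small clusters. For a single cluster of bounded microscopic size it is a quantitative form of the limit in \cite{MO}.

\begin{prop}\label{clu}
For every $\beta\in(0,1/2)$ there is $\gamma>0$ with the following property. Let $w_1,\dots,w_m$ have modulus at most $1-N^{-\gamma}$ and mutual distances at least $N^{-1/2+\beta}$. Let $\{1,\dots,k\}$ be partitioned into sets $I_1,\dots,I_m$, with $|z_j-w_c|\le N^{-1/2+\gamma}$ for $j\in I_c$. Then
\[
\rho_k(z_1,\dots,z_k)=\prod_{c=1}^m\det[K_N(z_i,z_j)]_{i,j\in I_c}+O(N^{k-\gamma}).
\]
\end{prop}

\pf{Proof} We take $\gamma=\ep$ small, and fix $A$. Let $Z^0$ be diagonal with entry $z_j^0=w_c$ for $j\in I_c$. Put $\zeta=Z-Z^0=\tO(N^{-1/2})$, $\psi^0=\psi(Z^0)$ and $\tau=N^{-\beta}+N^{-1/5}$. The words {\em block diagonal} and {\em off-block} refer to the partition $(I_c)$.

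{\em Coordinates.} Write
\[
U=WU_0,\qquad U_0=e^\Theta(1+D)^{1/2},\qquad D=D_b+D_o .
\]
Here $W$ is a block diagonal unitary, $\Theta$ is off-block and anti-Hermitian, and $D_b=\bigoplus_c D_c$ and $D_o$ are the block diagonal and off-block parts of $D$. Let $\U$ be the set where $D_b$, $D_o$ and $[\Theta,Z^0]$ have norm at most $\Lambda^5N^{-1/2}$. On it $U_0=1+\tO(\tau)$.

If $\Psi\le\Lambda N^{-1/2}$, then $D$ and the commutator of $Z^0$ with the unitary polar factor of $U$ are $O(\Lambda^2N^{-1/2})$. That factor is then close to a block diagonal unitary, so it has the form $We^\Theta$ with $\Theta$ small. The power series of the logarithm gives $[\Theta,Z^0]=O(\Lambda^2N^{-1/2})$. Thus $U\in\U$, and by Lemma \ref{conf} we may restrict (\ref{rho}) to $\U$.

For square complex matrices, $dU$ is a constant times $dD$ times Haar measure on the polar factor. Hence $dU=j(\Theta)\,d\Theta\,dD\,dW$ with $j$ bounded, and
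\[
\operatorname{vol}\U=\tO\Bigl(N^{-k^2/2}\prod\nolimits'\frac1{N|z_i^0-z_j^0|^2}\Bigr),
\]
the product being over pairs $i<j$ in different clusters. The factors of $\Pi(z)$ within a cluster are $\tO(1/N)$. The others equal $|z_i^0-z_j^0|^2(1+\tO(\tau))$. It follows that
\begin{equation}\label{vol}
c_N\Pi(z)\operatorname{vol}\U=\tO(N^k).
\end{equation}
So an error $\tO(\tau)$ in the integrand costs $\tO(\tau N^k)$ in $\rho_k^A$.

{\em The frame and the weight.} Build the frame from $Z$ and from $Z^0$ with the same $\xi_j$. Now $\|h_j'^{-1}\|=O(\Lambda)$, and w.o.p.\ $|P_j\xi_j|^2=N+\tO(\sqrt N)$ in both constructions. By induction on $j$, the two versions of $P_j$, $h_j'$ and $v_j$ differ by $\tO(N^{-1/2})$. So do the two versions of $\det h_j/\det h_j'$, which is the determinant of the identity plus a matrix of bounded rank and norm $\tO(1)$.

In the representation (\ref{y}) of $y_j$, both versions of $B_j$ have trace and norm $\tO(1)$, and they differ by $\tO(N^{-1/2})$ in norm. Hence w.o.p.\ $y_j=\tO(N^{-1/2})$, and its two versions differ by $\tO(1/N)$. Consequently $\omega=\tO(1)$, and we may evaluate $\omega$ and the frame at $Z^0$.

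Since $M(Q,A)^{-1}$ is bounded, we may also replace $(U,Z)$ by $(W,Z^0)$ in $J$, with error $\tO(\tau)$. At $Z^0$ we have $M(WQ,A)=\operatorname{diag}(W,1)M(Q,A)\operatorname{diag}(1,W^*)$, so the result does not depend on $W$. In summary, $\omega J\prod x_j^k$ equals, w.o.p.\ and up to $\tO(\tau)$, a random variable of size $\tO(1)$ that depends on neither $\zeta$ nor $U$.

{\em The exponent.} Put $\zeta'=W^*\zeta W$ and $E_b=\zeta-\zeta'=\bigoplus_cE_c$. Then
\begin{equation}\label{E}
E=U_0^{-1}[U_0,Z^0]+\zeta-U_0^{-1}\zeta'U_0=E_b+[\Theta+\tfrac12D_o,Z^0]+\tO(\tau N^{-1/2}),
\end{equation}
and the commutator on the right is off-block. The first term of $S$ is the sum of
\[
N\Tr\psi^0(Z^0-U_0^{-1}Z^0U_0),\qquad N\Tr\psi^0(\zeta-U_0^{-1}\zeta'U_0),\qquad N\Tr(\psi(Z)-\psi^0)E .
\]

The first of these is $N\sum\psi^0_j(z_j^0-z_i^0)(U_0)_{ij}(U_0^{-1})_{ji}$. Replacing $(1+D)^{1/2}$ by $(1+D_o)^{1/2}(1+D_b)^{1/2}$ changes $U_0$ by $\tO(1/N)$, and this sum by $\tO(N^{-1/2})$. After that it does not depend on $D_b$, which commutes with $\psi^0$ and $Z^0$.

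Because $\Tr\psi^0\zeta=\Tr\psi^0\zeta'$, the second equals $N\Tr[\psi^0,U_0]U_0^{-1}\zeta'$. This commutator is off-block and $\tO(N^{-1/2})$, while $\zeta'$ is block diagonal. So the second term is $\tO(\tau)$.

By (\ref{xh}) and the bound on the second derivatives of $\psi$,
\begin{equation}\label{dpsi}
\partial\psi(w_c)=O(N^{-1/5}),\qquad\bar\partial\psi(w_c)=-1+O(N^{-1/5}).
\end{equation}
With (\ref{E}), the third term is thus $-N\Tr\bar\zeta E_b+\tO(\tau)$.

The rest of $S$ is $-\frac12\Tr T^2+\tO(N^{-1/2})$. In it we may evaluate $h$, $x$, $\A$ at $Z^0$ and insert (\ref{E}). The trace then splits into block diagonal and off-block parts. Altogether,
\begin{equation}\label{S}
S=S_o-N\Tr\bar\zeta E_b-\frac N2\sum_c\Tr\bigl[a_cx(w_c)^2D_c^2+2a_c'x(w_c)D_cE_c+a_c''E_c^2\bigr]+\tO(\tau).
\end{equation}
Here $S_o$ depends only on $\Theta$ and $D_o$, and, with $h=h(w_c)$,
\[
a_c=\langle h^{-2}\rangle,\qquad a_c'=\langle h^{-2}(A-w_c)^*\rangle,\qquad a_c''=\langle(h^{-1}(A-w_c)^*)^2\rangle .
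\]
Lemma \ref{conf} gives $|e^S|\le C$, so dropping the error in (\ref{S}) changes $e^S$ by $\tO(\tau)$. Taking $\zeta=0$ and $D_b=0$ shows that $|e^{S_o}|\le C$.

{\em Integration.} The integral over $D_c$ is Gaussian. Since $a_cx(w_c)^2\ge c\Lambda^{-2}$ and $E_c=O(\Lambda N^{-1/2})$, it may be extended to all Hermitian matrices with negligible error. The outcome is a constant times
\[
\exp\Bigl(\tfrac N2\bigl(a_c'^2/a_c-a_c''\bigr)\Tr E_c^2\Bigr).
\]
Differentiating $\langle h^{-1}\rangle=1/t$ gives $\partial x=a_c'/a_c$, and then $\partial\psi=a_c''-a_c'^2/a_c$. By (\ref{dpsi}) this exponential is $1+\tO(\tau)$.

There remains the $W$-integral of $e^{-N\Tr\bar\zeta E_b}$, a function of modulus at most one. By the Harish-Chandra--Itzykson--Zuber formula \cite{IZ},
\[
\prod_{i<j\in I_c}|z_i-z_j|^2\int e^{-N\Tr\bar\zeta_c(\zeta_c-W_c^*\zeta_cW_c)}dW_c=\text{const}\cdot\det[K_N(z_i,z_j)]_{i,j\in I_c},
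\]
where $\zeta_c$ and $W_c$ are the blocks of $\zeta$ and $W$. Use (\ref{vol}), average over $A$, and choose $\ep$ small in terms of $k$ and $\beta$. We obtain
\[
\rho_k=C_0\prod_c\det[K_N(z_i,z_j)]_{i,j\in I_c}+O(N^{k-2\ep}),
\]
with $C_0$ independent of $\zeta$.

To find $C_0$, take smooth bumps $u_1,\dots,u_k\ge0$ of height one and radius $c\Lambda N^{-1/2}$. Place $u_j$ in the disk allowed for $z_j$, with the supports at least $c\Lambda N^{-1/2}$ apart. On these supports the product of determinants is $(N/\pi)^k$ up to a negligible error. By (A2),
\[
\int\rho_k\prod_ju_j(z_j)=\E\prod_jX(u_j)=(1+O(N^{-\ep}))\prod_j\frac N\pi\int u_j .
\]
Hence $C_0=1+O(N^{-\ep})$. \qed

\section{Number Statistics}

Let $\mathcal F$ be the class of uniformly bounded sequences of real Borel functions $f=f_N$ that are supported within $O(R)$ of $z_0$ and locally constant outside an $O(N^{-1/2})$-neighborhood of $\Gamma_N$. For these $V_N(f)=O(\nu)$. Note also that $\sqrt{V_N}$ is a seminorm, and that
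\begin{equation}\label{V}
V_N(u)\le C\min\Bigl(N\int_\D u^2,\ \int_\C|\nabla u|^2\Bigr).
\end{equation}

\begin{thm}\label{gd}
The conclusions of Theorem \ref{t3} hold for $\tY$ and every $f\in\mathcal F$.
\end{thm}

\pf{Proof} Fix an even integer $p$. Choose $\delta>0$ small in terms of $p$ and $\alpha$, then $\ep>0$ small in terms of $\delta$ and $p$, then $n_0$ large. Constants $C$ in exponents depend only on $p$. Let $C_*\ge1$ bound the constants $C_k$, $k\le p$, of Proposition \ref{iso}. We call a quantity {\em tiny} if it is $O(N^{-10p})$.

{\em The pieces.} Let $\varphi$ be smooth and supported in $\D$, with integral one and vanishing moments of orders $1,\dots,n_0$. Put $\varphi_\ell=\ell^{-2}\varphi(\cdot/\ell)$ and $\ell_j=2^jN^{-1/2+\delta}$. Let $j_*$ be the last index with $\ell_{j_*}\le\min(R,N^{-1/5})$. Then
\[
f=\sum_{j=0}^{j_*}f_j+f*\varphi_{\ell_{j_*}},\qquad f_0=f-f*\varphi_{\ell_0},\qquad f_j=f*(\varphi_{\ell_{j-1}}-\varphi_{\ell_j}).
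\]
By (A2), $X^\circ(f*\varphi_{\ell_{j_*}})\prec R/\ell_{j_*}$, which is smaller than $\sqrt\nu$ by a power of $N$.

Each $f_j$ is bounded and supported within $2\ell_j$ of $\Gamma_N$. Cut it with a smooth partition of unity $\{\theta\}$ subordinate to a grid of disks of radius $L_j=N^\ep\ell_j$. We call the nonzero functions $g=\theta f_j$ the {\em pieces of level $j$}. The {\em center} of a piece is that of its disk, and its {\em depth} is one minus the modulus of the center. There are $O(R/\ell_j)$ pieces of level $j$, and $O(1+\varrho/L_j)$ of them in any disk of radius $\varrho$. By (A2),
\begin{equation}\label{size}
X^\circ(g)\prec N^{2\ep}\quad(j\ge1),\qquad X^\circ(g)\prec N^{3\delta}\quad(j=0).
\end{equation}
For $j=0$ we have just bounded the number of eigenvalues in the disk. Moving the convolutions onto $\theta u$ shows that, for smooth $u$ on the disk,
\begin{equation}\label{van}
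\Bigl|\int gu\Bigr|\le CN^{-\ep n_0}\max_{i\le n_0}L_j^i\sup|\nabla^iu| .
\end{equation}
In particular $X^\circ(g)-X(g)$ is tiny for pieces whose disk lies in $\D$.

The following {\em isolation principle} is the main use of Proposition \ref{iso}. Let $g_1,\dots,g_q$ be pieces of level $j$, with $q\le p$, and let $w$ be the center of $g_q$. Suppose that the proposition applies, with $r\ge L_j$, to $w$ and any points from the supports of the other pieces. Then
\begin{equation}\label{tiny}
\E\,X(g_1)\cdots X(g_q)\ \text{ is tiny}.
\end{equation}
Indeed, expand the expectation in correlation functions. The support of $g_q$ is disjoint from the others, so $g_q$ has an integration variable to itself. Integrate over that variable first and use (\ref{van}).

Call a piece {\em interior} if its depth is at least $2N^{-\ep}$ (for $j\ge1$) or $2N^{-10\delta}$ (for $j=0$). In the mesoscopic setting all pieces are interior. Let $g_*$ be the sum of the interior pieces of level $0$. We first show that
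\begin{equation}\label{red}
\E\bigl(X^\circ(f)-X(g_*)\bigr)^2=o(\nu).
\end{equation}
To do so we sort the other pieces into $O(\log^2N)$ families, and show that the sum over each family has second moment $O(\nu N^{-\delta/2})$. Put $d_j=L_jN^{C_*\ep}$.

{\em Interior pieces of level $j\ge1$.} If two centers are more than $2d_j$ apart, (\ref{tiny}) applies in position (I). By (\ref{size}), the sum over these pieces has second moment at most $N^{C\ep}R/\ell_j\le\nu N^{-\delta+C\ep}$.

{\em Pieces near the edge.} Here $\nu=\sqrt N$. Let $\kappa_j=\max(N^{-1/3},2d_j)$. Pieces of depth below $-\kappa_j$ contribute nothing w.o.p., by (A3). By transversality there are $O(N^{1/6})$ pieces with depth in $[-\kappa_j,\kappa_j]$, and by (\ref{size}) their total is $\prec N^{1/6+3\delta}$.

Each remaining non-interior piece lies near a point where an arc of $\Gamma$ meets the unit circle. Sort these pieces by level, arc, point and dyadic range $[2\kappa,4\kappa]$ of depth, with $\kappa\ge\kappa_j/2$. A family has $O(\kappa/\ell_j)$ members. Along the arc near the point, $|z-z'|\le C\bigl||z|-|z'|\bigr|$. So two members whose centers are more than $2d_j$ apart are in position (II), and (\ref{tiny}) applies. For $j\ge1$ the second moment of the family is at most $N^{1/2-\delta+C\ep}$. For $j=0$ we have $\kappa\le N^{-10\delta}$, and it is at most $\kappa\ell_0^{-1}N^{6\delta+C\ep}\le N^{1/2-5\delta+C\ep}$. This proves (\ref{red}).

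{\em The main term.} Write $g_*=\sum_ag_a$ as the sum of its $O(\nu)$ pieces, and expand $\E X(g_*)^q$ for $q\le p$ into terms $\E X(g_{a_1})\cdots X(g_{a_q})$. By (\ref{size}) each term is $O(N^{C\delta})$. Link two indices if their centers are within $2L_0N^{10C_*\delta}$. Each piece is then linked to at most $N^{C\delta}$ pieces.

A term with an unlinked index is tiny, by (\ref{tiny}) in position (I) with $10\delta$ in the role of $\ep$. The terms whose linking graph has fewer than $q/2$ components number at most $\nu^{(q-1)/2}N^{C\delta}$. For small $\delta$ their total is $o(\nu^{q/2})$. What is left are the terms where $q$ is even and the graph is a pairing.

Define $\beta$ by $N^\beta=\sqrt\nu$. The terms in which two pairs come within $N^{-1/2+\beta}$ of each other again number at most $\nu^{(q-1)/2}N^{C\delta}$. For the others use Proposition \ref{clu} with the pairs as clusters. This is allowed for small $\delta$, since $\gamma$ depends only on $p$ and $\beta$. Up to $O(N^{-\gamma+C\delta})$, the term equals the product over its pairs $(a,b)$ of
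\[
c(a,b)=\frac N\pi\int g_ag_b-\iint g_a(z)g_b(w)|K_N(z,w)|^2 .
\]
We have dropped the tiny contribution $(N/\pi)^2\int g_a\int g_b$. The total error is $O(\nu^{q/2}N^{-\gamma+C\delta})=o(\nu^{q/2})$.

Now $c(a,b)=O(N^{C\delta})$, and it is negligible unless $a$ and $b$ are linked. So the excluded configurations may be restored. Since $\int|K_N(z,w)|^2dw=N/\pi$, the sum of all $c(a,b)$ is $V_N(g_*)$ up to a negligible error. Thus
\begin{equation}\label{mom}
\E X(g_*)^q=\mathbf 1_{q\text{ even}}\,(q-1)!!\,V_N(g_*)^{q/2}+o(\nu^{q/2}),\qquad q\le p .
\end{equation}
By (\ref{V}), $V_N(f*\varphi_{\ell_0})=O(R/\ell_0)=o(\nu)$. In the macroscopic setting $V_N(f_0-g_*)=O(N\ell_0N^{-10\delta})=o(\nu)$, and in the mesoscopic setting $f_0=g_*$. Hence $V_N(g_*)=V_N(f)+o(\nu)$.

The claims on the first two moments now follow from (\ref{red}) and (\ref{mom}). Suppose that $V_N(f)/\nu\to\sigma^2$. By (\ref{red}), any subsequential limit law of $X^\circ(f)/\sqrt\nu$ is also one of $X(g_*)/\sqrt\nu$. By (\ref{mom}) it has the moments of $\mathcal N(0,\sigma^2)$ up to order $p-1$. As $p$ is arbitrary, it is that law. \qed

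\section{Extension to General Entries}

We now compare $Y$ with the unconditioned matrix $\tY$. Expectations for the latter are written $\widetilde\E$. For either matrix and $\eta\ge0$ put
\[
L_\eta(z)=\log\det(\eta^2+|Y-z|^2),\qquad X_\eta(u)=\frac1{4\pi}\int\Delta u\,L_\eta,\qquad e_\eta(z)=\Tr\frac{\eta^2}{\eta^2+|Y-z|^2},
\]
and let $X^\circ_\eta(u)=X_\eta(u)-\frac N\pi\int_\D u$. Girko's formula says that $X_0=X$. The determinant is a sum of squared moduli of polynomials in $z$, so $L_\eta$ is subharmonic. Hence $X_\eta$ is integration against a {\em positive} measure of mass $N$.

Below, $u$ is a smooth, uniformly bounded real function, supported in a fixed disk, with $\|\Delta u\|_\infty\le N^C$. We use two regularizations, $\eta_1=N^{-29/20}$ and $\eta_2=N^{-8/7}$.

\begin{lemma}\label{swap}
We have $\E\Phi-\widetilde\E\Phi=O(1/N)$ in each of these cases:
\begin{enumerate}
\item[\rm(i)] $\Phi=e_\eta(z)$, with $\eta\in\{\eta_1,\eta_2\}$ and $z$ bounded;
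\item[\rm(ii)] $\Phi=X^\circ_{\eta_1}(u)^2$, with $\|\Delta u\|_1=O(N^{4/5})$;
\item[\rm(iii)] $\Phi=\exp(i\lambda X^\circ_{\eta_2}(u)/\sqrt\nu)$, with $\lambda$ real and fixed and $\|\Delta u\|_1=O(\nu\log N)$.
\end{enumerate}
\end{lemma}

\pf{Proof} This is the Lindeberg argument of \cite{TV2}, in the interpolated form of \cite{KY}. Let $Y^\theta$ have independent entries whose law is the mixture of the two entry laws with weights $1-\theta$ and $\theta$. Then $\frac d{d\theta}\E\Phi(Y^\theta)$ is a sum of $N^2$ differences. In each of them one entry is drawn from one law or the other.

Let $\G$ be the resolvent in (A1). The Ward identity gives $\eta|(\G^2)_{ab}|\le\max_a\Im\G_{aa}$, so $\eta\max|\G_{ab}|$ is nondecreasing in $\eta$. By (A1) at $\eta=1/N$, we get $\max|\G_{ab}|\prec(N\eta)^{-1}\le N^{9/20}$ for $\eta\in\{\eta_1,\eta_2\}$, simultaneously for bounded $z$. A resolvent expansion shows that this persists if one entry of the matrix is changed by $O(N^{-0.49})$. Consequently the $j$-th derivatives of $L_\eta$ and $e_\eta$ in that entry are $\prec(N\eta)^{-j}$. On the exceptional event, or if the entry is larger, the bound $\|\G\|\le1/\eta$ leaves a negligible contribution.

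Expand $\Phi$ in the chosen entry about zero. By Lemma \ref{match} the terms of order at most $100$ cancel. In case (i) the $N^2$ remainders total $N^{2-101/20+o(1)}$. In case (ii) there is an additional factor $N^{9/5}$, because $X_\eta^\circ(u)=O(N)$. In case (iii) each derivative costs at most $\sqrt\nu N^{1/7+o(1)}\le N^{11/28+o(1)}$, and the total is $N^{2-303/28+o(1)}$. \qed

\begin{lemma}\label{reg}
For both matrices and $\eta\in\{\eta_1,\eta_2\}$,
\begin{equation}\label{L1}
\E|X_\eta(u)-X(u)|\le C(1+\|\Delta u\|_1)(N\eta)^2\log^2N .
\end{equation}
If $u\in\mathcal F$, then also $|X^\circ(u)|+|X^\circ_\eta(u)|\prec\nu$.
\end{lemma}

\pf{Proof} The $j$-th diagonal entry of $(\eta^2+|\tY-z|^2)^{-1}$ is at most $(\eta^2+\operatorname{dist}_j^2)^{-1}$, where $\operatorname{dist}_j$ is the distance from column $j$ of $\tY-z$ to the span of the others. Given the others, the component of that column along a unit normal has density at most $1/(\pi s)$. This standard argument \cite{SST} gives $\widetilde\E e_\eta\le C(N\eta)^2\log N$. By Lemma \ref{swap}(i) the same holds for $Y$. Also $e_\eta\le e_{1/N}\prec1$ for all $\eta\le1/N$, by (A1).

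If the least singular value of $Y-z$ is at least $N^{-B}$, then $0\le L_\eta-L_0\le C_B\,e_\eta\log N$. The integral of $(L_\eta-L_0)^2$ over a fixed disk has expectation at most $N^C$. By (A4) and Cauchy--Schwarz, the remaining $z$ therefore contribute, in expectation, less than any given power of $N$ if $B$ is large. This proves (\ref{L1}). It also proves
\begin{equation}\label{dom}
X_\eta(u)-X(u)\prec1+\|\Delta u\|_1\qquad(\eta\le1/N).
\end{equation}
Integrate the averaged law in (A1) over $\eta\in[1/N,N^{100}]$. It follows that the difference between $L_{1/N}(z)$ and a deterministic function is $\prec1$, with the same function for $Y$ and $\tY$. Together with (\ref{dom}), this shows that the bound (A2) for $\tY$ holds for $Y$ as well, and for $X^\circ_\eta$ as well as $X^\circ$.

Finally, any $u\in\mathcal F$ lies between smooth functions $u_-\le u_+$ with $\|\Delta u_\pm\|_1=O(\nu)$ and $N\int(u_+-u_-)=O(\nu)$. Since $X$ and $X_\eta$ are positive, the last claim follows. \qed

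\pf{Proof of Theorem \ref{t3}} First let $u\in\mathcal F$ be smooth with $\|\Delta u\|_1=O(N^{4/5})$. Multiplying the two bounds of Lemma \ref{reg}, we get for both matrices
\[
\E\bigl(X_{\eta_1}(u)-X(u)\bigr)^2\le\nu N^{4/5-9/10+o(1)}=o(\nu).
\]
Lemma \ref{swap}(ii) and Theorem \ref{gd} then give
\begin{equation}\label{sec}
\E X^\circ(u)^2=V_N(u)+o(\nu).
\end{equation}

Let $f^{(1)}$ and $f^{(2)}$ be the mollifications of $f$ at the scales $N^{-4/5}$ and $N^{-1/2}/\log N$. Let $0\le b\le1$ be a cutoff, smooth on the scale $N^{-4/5}$, that equals one within $N^{-4/5}$ of $\Sigma_N$ and vanishes beyond three times that distance. Then $|f-f^{(1)}|\le Cb$, and (\ref{sec}) applies to $b$, $f^{(1)}$, $f^{(2)}$ and $f^{(1)}-f^{(2)}$.

We have $N\int b=O(\nu N^{-3/10})=o(\sqrt\nu)$. By (\ref{V}), $V_N(b)$, $V_N(f^{(1)}-f^{(2)})$ and $V_N(f-f^{(2)})$ are all $o(\nu)$. Hence $\E X(b)^2=o(\nu)$, and
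\[
\E\bigl(X^\circ(f)-X^\circ(f^{(2)})\bigr)^2=o(\nu).
\]
With (\ref{sec}) for $f^{(2)}$, this proves the formula for the second moment.

Next, $\|\Delta f^{(2)}\|_1=O(\nu\log N)$. By (\ref{L1}), for both matrices
\[
\nu^{-1/2}\,\E|X_{\eta_2}(f^{(2)})-X(f^{(2)})|\le N^{1/4-2/7+o(1)}\to0 .
\]
So Lemma \ref{swap}(iii) transfers the central limit theorem for $f^{(2)}$ from $\tY$ to $Y$, and hence gives it for $f$. Bounded second moments imply uniform integrability. Passing to subsequences along which $V_N(f)/\nu$ converges, we obtain $\E X^\circ(f)=o(\sqrt\nu)$. \qed

\pf{Proof of Theorems \ref{t1} and \ref{t2}} It remains to evaluate $V_N(f)$ when $f$ is the indicator of the region. Remove disks of radius $\varrho R$ about the endpoints of the arcs, their intersections, and their crossings with the unit circle. These contribute $O(\varrho\nu)$. The rest of the boundary, magnified by $\sqrt N$, is locally close to a straight line, uniformly along its length. A line contributes, per unit length,
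\[
\frac{N^2}{\pi^2}\iint_{a<0<b}e^{-N(b-a)^2}da\,db\int_{-\infty}^\infty e^{-Ny^2}dy=\frac{\sqrt N}{2\pi^{3/2}} .
\]
Letting $N\to\infty$ and then $\varrho\to0$ gives $V_N(f)/\nu\to\sigma^2$. Now apply Theorem \ref{t3}. \qed

\section{Appendix}

Here are the published results used above. In each, $Y$ has independent entries distributed as $\chi/\sqrt N$, with $\chi$ as in (\ref{chi}); condition (\ref{nd}) is not required.

\medskip\noindent{\bf (A1) Local law for the Hermitization} (\cite{AEK1,AEK2}; see also \cite{BYY} and, near the edge, \cite{CES1}). Let $v>0$ solve $v=(\eta+v)/((\eta+v)^2+|z|^2)$, and put
\[
\G=\begin{pmatrix}-i\eta&Y-z\\(Y-z)^*&-i\eta\end{pmatrix}^{-1},\qquad
\mathfrak m=\frac1{(\eta+v)^2+|z|^2}\begin{pmatrix}i(\eta+v)&-z\\-\bar z&i(\eta+v)\end{pmatrix}\otimes1_N .
\]
Then $\mathfrak m$ is bounded. Simultaneously for bounded $z$ and all $\eta$ in the stated ranges,
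\[
\max_{a,b}|\G_{ab}-\mathfrak m_{ab}|\prec\frac1{\sqrt{N\eta}}\quad(N^{-1}\le\eta\le1),\qquad
\frac1{2N}\Tr\G-iv\prec\frac1{N\eta}\quad(N^{-1}\le\eta\le N^{100}).
\]
The constants depend on $\chi$ only through bounds on its moments.

\medskip\noindent{\bf (A2) Local circular law, edge included} \cite{AEK1,AEK2}. Suppose that $\chi$ has a bounded density, as it does for $\tY$. Uniformly over $C^2$ functions $u$ supported in a fixed disk with $\|\Delta u\|_\infty\le N^C$, we have $X^\circ(u)\prec1+\|\Delta u\|_1$.

\medskip\noindent{\bf (A3) No outliers} \cite{AEK1,AEK2,AK}. W.o.p.\ $\|Y\|\le3$. For every $\ep>0$ there is $c>0$ such that w.o.p.\ $|Y-z|^2\ge c$ for all $|z|\ge1+\ep$. If $\chi$ has a bounded density, then w.o.p.\ the spectral radius is at most $1+N^{-1/2+\ep}$.

\medskip\noindent{\bf (A4) Least singular value} \cite{TV1}. For every $B'$ there is $B$ such that, uniformly for bounded $z$, the least singular value of $Y-z$ is below $N^{-B}$ with probability $O(N^{-B'})$.

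\end{document}
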